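\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
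\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}

\begin{document}
\title{Moduli of Bridgeland semistable objects\\ on projective varieties as moduli of modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Ohkawa \cite{Oh} identified the moduli spaces of semistable sheaves on $\PP^2$ with King's moduli spaces of modules over algebras with three vertices. Under this identification, Bridgeland wall-crossing becomes variation of King's weight. We obtain a description of this kind for Bridgeland semistable objects on an arbitrary smooth projective variety. Whenever the moduli space is projective, the moduli \emph{stack} is isomorphic to the stack of semistable modules over a finite dimensional algebra which satisfy explicit trace identities. All nearby stability conditions are obtained by changing the weight. In particular these stacks are GIT quotients, and every wall-crossing is a variation of GIT quotients. Exceptional collections cannot give this, even on $\PP^3$. We replace them by an existence theorem for vector bundles on stacks.

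\subsection{Moduli of Bridgeland semistable objects}\label{insetup}

Let $X$ be a smooth projective variety and $\Lambda$ a lattice quotient of its numerical Grothendieck group. Let $\Stab(X)$ be the space of stability conditions on $D^b(X)$ with the support property with respect to $\Lambda$ \cite{Br1}. We fix $\sigma=(Z,\p)\in\Stab(X)$, $\alpha\in\Lambda$ and $\phi\in\R$ with $Z(\alpha)\in\R_{>0}e^{\sqrt{-1}\pi\phi}$. Let $\M_\sigma(\alpha)$ be the stack of objects of $\p(\phi)$ of class $\alpha$, which we assume to be non-empty. We consider the following condition.
\begin{itemize}
\item[(P)] $\M_\sigma(\alpha)$ is an open substack of finite type of Lieblich's stack of complexes \cite{Lie}, and it has a good moduli space $M_\sigma(\alpha)$ which is a projective scheme.
\end{itemize}
The general existence theory for good moduli spaces is in \cite{AHH}. By the recent preprints \cite{Li}, \cite{LLL} and \cite{Pr}, every $X$ has a distinguished component $\Stab^\dagger(X)$ of stability conditions, and (P) holds for all $\sigma\in\Stab^\dagger(X)$ and all $\alpha$. We use these three papers only as a source of (P).

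The known GIT descriptions of $\M_\sigma(\alpha)$ come from derived equivalences. On $\PP^2$, the results of Le Potier \cite{P} and Ohkawa \cite[Main Theorem~1.3]{Oh} were extended to all geometric stability conditions in \cite{ABCH} and \cite{LZ}. Del Pezzo surfaces of Picard rank two are treated in \cite{AM}; see also \cite{Mai}. On K3 and abelian surfaces one can pass to twisted sheaves on a Fourier--Mukai partner \cite{MYY}, \cite{BM}. On a general $X$, Gieseker semistable sheaves embed into Kronecker modules \cite{AK}. For Bridgeland semistable objects there is a quotient presentation \'etale locally on $M_\sigma(\alpha)$ \cite{AHR}, but to our knowledge it was not known that $\M_\sigma(\alpha)$ is a global quotient stack.

\subsection{Vector bundles on stacks}

Let $\X$ be an algebraic stack of finite type with affine diagonal, and let $\pi\colon\X\to M$ be a good moduli space. Over each closed point $x\in M$ there is a unique closed point of $\X$, and its stabilizer $G_x$ is reductive. For a perfect complex $W$ on $\X$, the derived fiber $W_x$ at this point is a complex of representations of $G_x$. We call $W$ \emph{positive} if, for every $x$, each irreducible constituent of $H^*(W_x)$ has positive multiplicity in $\sum_i(-1)^i[H^i(W_x)]$.

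\begin{thm}\label{bundle}
Suppose that $M$ is a quasi-projective scheme and that $W$ is positive. Then there are a vector bundle $V$ on $\X$ and an integer $m>0$ such that $[V]=m[W]$ in the Grothendieck group of perfect complexes on $\X$.
\end{thm}

This is proved in \S\ref{construction}. For a $\Gm$-gerbe and a complex of weight one, the existence of a non-zero bundle of weight one is Gabber's theorem on the Brauer group. We take from de Jong's proof of that theorem \cite{dJ} the use of kernels of general maps and the induction on the dimension of the bad locus. Patching by means of $K$-theory and finite flat covers goes back to Gabber's proof in the affine case \cite{Ga}. The tensor product construction in \cite{dJ} is special to gerbes, and we replace it by an interpolation of extension classes.

\subsection{Trace preserving modules}\label{intrace}

Let $A=\bigoplus_{t\ge0}A_t$ be a graded algebra with finite dimensional pieces, where $A_0$ is spanned by orthogonal idempotents $e_1,\dots,e_r$. Suppose that we are given a subspace $S\subset A_1$ of central elements and a linear map $\Tr\colon A_1\to S$. For $k\ge2$, let $B$ be the finite dimensional algebra whose modules are the graded $A$-modules
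\[
N=N_0\oplus\dots\oplus N_k .
\]
Its quiver has $r(k+1)$ vertices and no oriented cycles. We consider a dimension vector $d$ for which $\dim e_jN_t=n_j$ does not depend on $t$, and put $n=\sum n_j$. After a choice of bases, $a\in A_1$ acts by $n\times n$ matrices $\rho_t(a)\colon N_t\to N_{t+1}$.

\begin{defn}
The module $N$ is trace preserving if the following hold.
\begin{itemize}
\item[\rm(T1)] For each $t$, the linear map $\rho_t\colon S\to\Hom(N_t,N_{t+1})$ has rank at most one.
\item[\rm(T2)] For all $z\in S$ and $a\in A_1$ we have
\[
\tr\big(\adj(\rho_0(z))\,\rho_0(a)\big)\cdot\rho_0(z)=\det(\rho_0(z))\cdot\rho_0(\Tr a),
\]
where $\adj$ is the adjugate matrix.
\end{itemize}
\end{defn}

This is a homogeneous form of Procesi's notion of a trace preserving representation \cite{Pc2}. The equations define a $\GL(d)$-invariant closed subscheme $R$ of the affine scheme of $B$-modules of dimension vector $d$. Let $\theta$ be a real weight with $\theta(d)=0$. Following King \cite{K}, $N$ is $\theta$-semistable (resp.\ $\theta$-stable) if $\theta(N')\ge0$ (resp.\ $>0$) for all submodules $0\ne N'\subsetneq N$. We put
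\[
\M^{\tr}_B(d,\theta)=[R^{\theta\text{-ss}}/\GL(d)],\qquad M^{\tr}_B(d,\theta)=R^{\theta\text{-ss}}/\!\!/\GL(d).
\]
They are closed in King's moduli stack $\M_B(d,\theta)$ and moduli space $M_B(d,\theta)$ respectively.

\subsection{Application to Bridgeland semistable objects}

\begin{mainthm}\label{main}
Let $X$ be any smooth projective variety, and suppose that $(\sigma,\alpha)$ satisfies {\rm(P)}. Then there are $B$, $d$, $\theta$ as above and an isomorphism of stacks
\[
\Phi\colon\M_\sigma(\alpha)\cong\M^{\tr}_B(d,\theta).
\]
It induces an isomorphism $M_\sigma(\alpha)\cong M_B^{\tr}(d,\theta)$, and $E$ is stable if and only if $\Phi(E)$ is stable. Moreover, each of the following can be arranged by a suitable choice of the data.
\begin{itemize}
\item[\rm(i)] The quiver of $B$ has three vertices, $d=(n,n,n)$ and $\theta=(-2,1,1)$.
\item[\rm(ii)] If all objects of $\M_\sigma(\alpha)$ are stable, then $\M^{\tr}_B(d,\theta)=\M_B(d,\theta)$.
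\item[\rm(iii)] There is a continuous map $\tau\mapsto\theta_\tau$ on a neighborhood of $\sigma$ in $\Stab(X)$, with $\theta_\sigma=\theta$, such that $\Phi$ restricts to isomorphisms $\M_\tau(\alpha)\cong\M_B^{\tr}(d,\theta_\tau)$ which match the stable loci.
\end{itemize}
\end{mainthm}

The proof occupies \S\ref{modules}--\S\ref{wall}. Projectivity of $M_\sigma(\alpha)$ is also necessary for the conclusion, since $M_B(d,\theta)$ is projective. When there are no strictly semistable objects, the bundle needed in the proof is supplied by Gabber's theorem. For a fine moduli space one can take $n=1$, and (ii) becomes the familiar realization of a projective scheme by thin modules (cf.\ \cite{Hi}). The essential case is that of strictly semistable objects, which includes every wall.

The most literal extension of Ohkawa's theorem would take $B=\End(T)$ and $\Phi=\mathbf{R}\Hom(T,\,\cdot\,)$ for a tilting object $T$, whenever $X$ has one. We show in \S\ref{P3} that this is false.

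\begin{prop}\label{notilt}
There are a stability condition on $\PP^3$ and a semistable object $E$ such that, for every tilting object $T\in D^b(\PP^3)$, the complex $\mathbf{R}\Hom(T,E)$ has cohomology in more than one degree.
\end{prop}

On $\PP^2$, Ohkawa's description remains more explicit than ours. Our algebra depends on $(\sigma,\alpha)$, and $\Phi$ is built from an ample line bundle on $M_\sigma(\alpha)$, so we do not obtain a new proof of projectivity. We do not know whether, in the presence of strictly semistable objects, some other algebra makes the trace identities unnecessary.

\subsection{Wall-crossing}

Let $\sigma$ lie on a wall, and let $\tau_+$ and $\tau_-$ be nearby points of adjacent chambers. By (iii), the diagram $M_{\tau_+}(\alpha)\to M_\sigma(\alpha)\leftarrow M_{\tau_-}(\alpha)$ is the diagram
\[
R/\!\!/_{\theta_{\tau_+}}\GL(d)\longrightarrow R/\!\!/_{\theta}\GL(d)\longleftarrow R/\!\!/_{\theta_{\tau_-}}\GL(d)
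\]
of quotients of one affine scheme. Thus the variation of GIT quotients \cite{Th}, which is used in \cite[\S6]{Oh} for Hilbert schemes of points on $\PP^2$, describes Bridgeland wall-crossing in every dimension.

\medskip
\noindent\textbf{Convention.}
The ground field is $\C$, and schemes and algebraic stacks other than Lieblich's stack are of finite type. Points of schemes are closed points. For an open subset $U\subset M$, a sheaf \emph{over} $U$ is a sheaf on $\pi^{-1}(U)$. The multiplicity of an irreducible representation $\varrho$ in $F$ is written $m_\varrho(F)$. We put $\dim\emptyset=-1$.

\section{Generalities}

\subsection{Stability conditions near $\sigma$}

The following consequence of the support property is well known (cf.\ \cite[\S9]{Br2}). For $\tau$ near $\sigma$, the stack $\M_\tau(\alpha)$ is formed with the phase in $(\phi-\frac12,\phi+\frac12)$.

\begin{lem}\label{near}
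Let $\tau$ be sufficiently close to $\sigma$, and let $E$ be an object of class $\alpha$. Then $E$ is $\tau$-semistable (resp.\ $\tau$-stable) with phase in $(\phi-\frac12,\phi+\frac12)$ if and only if $E\in\p(\phi)$ and
\[
\Ima\big(Z_\tau(F)/Z_\tau(\alpha)\big)\le0\quad(\text{resp. }<0)
\]
for all subobjects $0\ne F\subsetneq E$ in $\p(\phi)$.
\end{lem}

\begin{proof}
The $\sigma$-stable objects with $|Z|\le4|Z(\alpha)|$ have finitely many classes. Choose $0<\varepsilon<\frac18$ such that none of them has phase in $[\phi-2\varepsilon,\phi+2\varepsilon]\setminus\{\phi\}$. Take $\tau$ so close to $\sigma$ that phases change by less than $\varepsilon$ and masses by a factor less than $2$. Then every $\tau$-semistable object with phase within $\varepsilon$ of $\phi$ and with $|Z_\tau|\le2|Z(\alpha)|$ lies in $\p(\phi)$.

This applies to the objects of $\M_\tau(\alpha)$, and to the $\tau$-stable factors of any $E\in\p(\phi)$ of class $\alpha$. Hence the Harder--Narasimhan and Jordan--H\"older filtrations of such an $E$ with respect to $\tau$ are filtrations in $\p(\phi)$. Conversely, an exact sequence in $\p(\phi)$ is exact in the heart $\p_\tau((\phi-\frac12,\phi+\frac12])$. The lemma follows.
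\end{proof}

Put $\Theta=[\mathbb{A}^1/\Gm]$. By the Rees construction, morphisms $\Theta\to\M_\sigma(\alpha)$ with $1\mapsto E$ correspond to finite $\Z$-indexed filtrations of $E$ in $\p(\phi)$, and $0$ is sent to the associated graded object (cf.\ \cite[\S7]{AHH}). Indeed, an equivariant perfect complex on $X\times\mathbb{A}^1$ is a sequence $\cdots\to E_{i+1}\to E_i\to\cdots$ running from $0$ to $E$, whose cones are the weight summands of the central fiber. Likewise, morphisms $\Theta\to\M_B(d,\theta)$ correspond to filtrations by submodules on which $\theta$ vanishes. In particular every closed point of $\M_\sigma(\alpha)$ is a direct sum of stable objects.

\subsection{Good moduli spaces}

Let $\pi\colon\X\to M$ be as in Theorem~\ref{bundle}. Fix a locally closed embedding $M\subset\PP^q$ and write $P(l)=P\otimes\pi^*\mo(l)$. We use the following results.
\begin{itemize}
\item[(G1)] \cite{Al} The map $\pi$ is universally closed, and any base change of it is a good moduli space. The functor $\pi_*$ is exact on quasi-coherent sheaves and preserves coherence. As the diagonal is affine, the higher direct images vanish.
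\item[(G2)] \cite[Theorem~4.12]{AHR} Each $x\in M$ has an \'etale neighborhood over which $\X$ becomes $[\Spec D/G_x]$, the closed point over $x$ being a fixed point.
\end{itemize}
By (G1), an open condition on $\X$ which holds at the closed point over $x$ holds over a neighborhood of $x$. Furthermore, for a vector bundle $P$ and a coherent sheaf $Q$, the map from the stalk of $\pi_*\sHom(P,Q)$ at $x$ to the space of $G_x$-maps between the fibers is surjective. In the situation of (G2), it follows that any vector bundle $P$ is isomorphic, over a neighborhood of $x$, to the bundle associated with the representation $P_x$.

\begin{lem}\label{bertini}
Let $U\subset U'\subset M$ be open, and let $P,Q$ be coherent sheaves over $U'$ which are locally free over $U$. Suppose that
\[
m_\varrho(P_x)\ge m_\varrho(Q_x)+\dim M
\]
for all $x\in U$ and all constituents $\varrho$ of $Q_x$. If a finite dimensional subspace $H\subset\Hom(P,Q)$ generates $\pi_*\sHom(P,Q)$, then a general element of $H$ is surjective over $U$.
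\end{lem}

\begin{proof}
The pairs $(x,s)$ such that $s_x$ is not surjective form a closed subset of $U\times H$, namely the image of the support of the universal cokernel. For fixed $x$, the space $H$ surjects onto $\Hom_{G_x}(P_x,Q_x)$. This is a product of spaces of matrices, and in each factor the non-surjective matrices have codimension $m_\varrho(P_x)-m_\varrho(Q_x)+1>\dim M$. So the closed subset has dimension less than $\dim H$.
\end{proof}

\section{Construction of vector bundles}\label{construction}

In this section $W$ is a positive perfect complex on $\X$, and $\Sigma_x$ is the set of irreducible constituents of $H^*(W_x)$. For an open subset $U\subset M$, let $\V(U)$ be the exact category of vector bundles $V$ over $U$ such that all constituents of $V_x$ lie in $\Sigma_x$, for every $x\in U$. We call $V\in\V(U)$ a \emph{generator} over $U$ if every element of $\Sigma_x$ occurs in $V_x$, for every $x\in U$.

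\subsection{Normalization of generators}

We first show that a generator can be replaced by one whose class is prescribed by $W$. Two such generators can then be compared where both are defined.

\begin{lem}\label{class}
For the open subsets $U$ which have a generator, there are classes $\cl(W)\in K_0(\V(U))$ which are compatible with restriction and which map to $[W]$ in the Grothendieck group of perfect complexes over $U$.
\end{lem}

\begin{proof}
Fix $a$ such that all $W_x$ lie in degrees $\ge a$. For $b\ge a$, let $\T_b$ consist of the perfect complexes $P$ over $U$ such that each $H^*(P_x)$ lies in degrees $[a,b]$ and has its constituents in $\Sigma_x$. A \emph{cover} of $P\in\T_b$ is a map $V[-b]\to P$, with $V\in\V(U)$, which is surjective on the $b$-th cohomology sheaf.

Covers exist. Indeed, let $V_0$ be a generator and $x\in U$. Choose a homogeneous form $f$ whose non-vanishing locus in $U$ is an affine neighborhood of $x$. Over this neighborhood there is no higher cohomology, so $\Hom(V_0[-b],P)$ surjects onto $\Hom_{G_x}(V_{0,x},H^b(P_x))$. Thus finitely many such maps are jointly surjective near $x$. They extend over $U$ after multiplication by a power of $f$, and a finite direct sum of the resulting maps is a cover.

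We define $\cl\colon\T_b\to K_0(\V(U))$, additive on triangles in $\T_b$, by induction on $b$. An object of $\T_a$ is $V[-a]$ with $V\in\V(U)$, and we assign to it $(-1)^a[V]$. For $b>a$, the cone $C_V$ of a cover lies in $\T_{b-1}$, and we put
\[
\cl(P)=(-1)^b[V]+\cl(C_V).
\]
If $V'$ is another cover, then so is $V\oplus V'$, and there is a triangle $C_V\to C_{V\oplus V'}\to V'[1-b]$ in $\T_{b-1}$. Hence $\cl(P)$ does not depend on the cover. Given a triangle $P'\to P\to P''$ in $\T_b$, take covers $V'$ of $P'$ and $V$ of $P$. Then $V'$, $V'\oplus V$ and $V$ cover $P'$, $P$ and $P''$. Their cones form a triangle by two applications of the octahedral axiom, which proves additivity. Finally $W\in\T_b$ for large $b$, and covers restrict to covers.
\end{proof}

\begin{lem}\label{proj}
Every class of positive rank in $K_0(\PP^q)$ has a positive multiple which is the class of a vector bundle.
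\end{lem}

\begin{proof}
Let $\mathcal{C}\subset K_0(\PP^q)\otimes\R=\R[h]/(h^{q+1})$ be the convex cone generated by vector bundles, where $1+h=[\mo(1)]$. For $l>0$ it contains $(1+h)^l$. It also contains $q+1-(1+h)^l$, the class of the kernel of a surjection $\mo^{q+1}\to\mo(l)$. Let $j\ge1$, and suppose that the closure $\overline{\mathcal C}$ contains $\pm h^i$ for all $i>j$. Discard those terms from the two classes, divide by $\binom lj$ and let $l\to\infty$. We find $\pm h^j\in\overline{\mathcal C}$. By descending induction, $\overline{\mathcal C}$ is the half space of non-negative rank, so $\mathcal C$ contains its interior. A rational point of $\mathcal C$ is a non-negative rational combination of classes of bundles.
\end{proof}

\begin{lem}\label{normal}
If $U$ has a generator, then it has a generator $V$ with $[V]=m\cl(W)$ in $K_0(\V(U))$ for some $m>0$.
\end{lem}

\begin{proof}
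Write $\cl(W)=[P]-[Q]$ with $P,Q\in\V(U)$, and let $s\ge1$ bound the rank of $P$. Positivity of $W$ gives $m_\varrho(Q_x)<m_\varrho(P_x)\le s$ for $\varrho\in\Sigma_x$. Choose $l$ such that $\pi_*\sHom(P(-l),Q)$ is globally generated. By Lemma~\ref{proj} there are an integer $c>\dim M$ and a bundle $F$ on $\PP^q$ with
\[
[F]=c(s+1)-cs[\mo(-l)].
\]
For $\varrho\in\Sigma_x$ we have
\[
cs\,m_\varrho(P_x)-c(s+1)\,m_\varrho(Q_x)\ge c\,(s-m_\varrho(Q_x))\ge c .
\]
So Lemma~\ref{bertini} gives a surjection $P(-l)^{cs}\to Q^{c(s+1)}$. Let $K$ be its kernel. Then $V=K\oplus(P\otimes\pi^*F)$ lies in $\V(U)$ and has class $c(s+1)\cl(W)$. It is a generator because $W$ is positive.
\end{proof}

\subsection{Gluing of generators}

\begin{prop}\label{glue}
Suppose that $U_1$ and $U_2$ have generators, and let $\Xi\subset U_1\cup U_2$ be a finite set. Then some open set containing $(U_1\cap U_2)\cup\Xi$ has a generator.
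\end{prop}

\begin{proof}
Put $Y=U_1\cap U_2$ and $\Xi_i=(\Xi\cap U_i)\setminus Y$.

\smallskip
\noindent\textbf{Step 1.}
By Lemma~\ref{normal} there are generators $V_i$ over $U_i$ of class $m\cl(W)$, with the same $m$. Then $[V_1]=[V_2]$ in $K_0(\V(Y))$. By Heller's criterion \cite{He}, there are exact sequences in $\V(Y)$ and an isomorphism
\[
0\to P\to D_i\to Q\to0\quad(i=1,2),\qquad V_1\oplus D_1\cong V_2\oplus D_2=:F .
\]
To see this, write $V_1-V_2$ as a signed sum of defining relations of $K_0$, move all negative terms to the other side, and take direct sums. Each exact sequence involved contributes its middle term to one $D_i$ and the sum of its end terms to the other. Let
\[
\xi_i\in\Ext^1(Q,P)=H^1(Y,\pi_*\sHom(Q,P))
\]
be the class of $D_i$.

\smallskip
\noindent\textbf{Step 2.}
Let $\overline M$ be the closure of $M$ in $\PP^q$. Choose forms $f_1,f_2$ of the same degree $e>0$ such that $f_i$ vanishes on $\overline M\setminus U_i$ and at no point of $\Xi_i$. The set $O_i=\overline M\cap\{f_i\neq0\}$ is affine, and $\Xi_i\subset O_i\subset U_i$. The locus in $O_1\cap Y$ where $f_2\ne0$ is the affine scheme $O_1\cap O_2$, on which $\xi_2$ vanishes. Hence a power of $f_2$ kills $\xi_2$ on $O_1\cap Y$. The same holds with the indices exchanged. Replacing $f_1$ and $f_2$ by equal powers, we may assume
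\[
f_2\xi_2|_{O_1\cap Y}=0,\qquad f_1\xi_1|_{O_2\cap Y}=0 .
\]
Let $D\in\V(Y)$ be the extension of $Q$ by $P(e)$ with class $f_1\xi_1+f_2\xi_2$. Since $f_i$ is invertible on $O_i$, we have $D\cong D_i$ over $O_i\cap Y$. For every $x\in Y$ we have $D_x\cong P_x\oplus Q_x$, and therefore
\begin{equation}\label{fibers}
F_x\cong V_{1,x}\oplus D_x .
\end{equation}

\smallskip
\noindent\textbf{Step 3.}
Extend the restriction of $D_i$ over $O_i\cap Y$ to a coherent sheaf $\overline D_i$ over $O_i$. Since $O_1\cap O_2\subset Y$, we can glue to obtain coherent sheaves $\overline F$ and $\overline D$ over $Y\cup O_1\cup O_2$. They equal $F$ and $D$ over $Y$, and they equal $V_i\oplus\overline D_i$ and $\overline D_i$ over $O_i$.

Fix $c>\dim M$. For large $l$, take a finite dimensional space of sections which generates $\pi_*\sHom(\overline F^{\,c},\overline D^{\,c}(l))$, and let
\[
s\colon\overline F^{\,c}\to\overline D^{\,c}(l)
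\]
be a general element. By (\ref{fibers}) and Lemma~\ref{bertini}, $s$ is surjective over $Y$, and $\ker s$ is a generator there.

Let $x\in\Xi_i$, and trivialize $\mo(l)$ near $x$. The component $\overline D_i^{\,c}\to\overline D_i^{\,c}$ of $s$ is an element of the stalk of $\pi_*\sEnd(\overline D_i^{\,c})$, which is a finite $\mo_{M,x}$-algebra. It is a unit as soon as it is a unit modulo $\mathfrak m_x$, and this is a non-empty open condition on $s$. So this component is invertible over a neighborhood of $x$, and there $\ker s\cong V_i^{\,c}$. Thus $\ker s$ is a generator over a neighborhood of $Y\cup\Xi$.
\end{proof}

\subsection{Proof of Theorem~\ref{bundle}}

By Lemmas~\ref{class} and \ref{normal}, it is enough to find a generator over $M$.

\smallskip
\noindent\textbf{Step 1.} \emph{If $M$ is covered by open sets which have generators, then $M$ has a generator.}

By Proposition~\ref{glue} and induction, every finite subset of $M$ lies in an open set with a generator. Let $c\ge-1$ be the least integer such that every finite subset lies in an open set $U$ with a generator and with $\dim(M\setminus U)\le c$. Suppose that $c\ge0$, and let $\Xi_0$ be a finite set. Choose such an open set $U_1\supset\Xi_0$. Choose another one, $U_2$, containing $\Xi_0$ and a point of each irreducible component of $M\setminus U_1$. Then $\dim(M\setminus(U_1\cup U_2))<c$. So there is a finite set $\Xi\subset U_1\cup U_2$ which meets every $c$-dimensional component of $M\setminus(U_1\cap U_2)$. The open set given by Proposition~\ref{glue} contains $\Xi_0$, and its complement has dimension less than $c$. This contradicts the choice of $c$. Hence $c=-1$.

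\smallskip
\noindent\textbf{Step 2.} \emph{Generators exist \'etale locally on $M$.}

Base change on $M$ preserves the groups $G_x$ and the positivity of $W$. In the situation of (G2), $W$ is a bounded complex of equivariant vector bundles. After shrinking, each term is associated with a representation of $G_x$. By positivity, $\sum(-1)^i[H^i(W_x)]$ is the class of a representation. The associated bundle has the same class as $W$, so it is a generator.

\smallskip
\noindent\textbf{Step 3.} \emph{Generators exist Zariski locally on $M$.}

By Step~2 and the local structure of \'etale maps, each point has an affine neighborhood $U=\Spec C$ with a surjective \'etale map $U^\sharp=\Spec\,(C[t]/(p))_g\to U$ such that $p$ is monic and $U^\sharp$ has a generator. Let $U'\to U$ be the finite flat cover obtained by successively adjoining all the roots $t_i$ of $p$. The open sets $\{g(t_i)\ne0\}$ cover $U'$, and each maps to $U^\sharp$ over $U$. Step~1, applied to $\X\times_MU'\to U'$, gives a generator $V'$ over $U'$. Its direct image is a vector bundle over $U$. The fiber of this bundle at $x$ is filtered by the representations $V'_{x'}$, where $x'$ runs over the points above $x$. So it is a generator.

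\smallskip
Steps 1 and 3 prove the theorem. \qed

\section{Modules associated to semistable objects}\label{modules}

From now on we assume (P), and put $\X=\M_\sigma(\alpha)$ and $M=M_\sigma(\alpha)$. The diagonal of Lieblich's stack is affine, so the previous sections apply.

\subsection{Vector bundles on $\M_\sigma(\alpha)$}\label{taut}

A closed point of $\X$ is an object $E=\bigoplus_iE_i\otimes H_i$, where the $E_i$ are distinct stable objects and the $H_i$ are vector spaces. Its stabilizer is $G_x=\prod\GL(H_i)$.

Let $\Gamma\subset\Lambda$ be the set of classes of non-zero subquotients in $\p(\phi)$ of objects of $\X$. It is finite by the support property, and $\Rea(Z/Z(\alpha))$ is positive on it. So the linear forms which are positive on $\Gamma$ make up a non-empty open cone. We choose integral forms $\lambda_1,\dots,\lambda_r$ in this cone. We may take $r=1$, or we may take a basis of $\Hom(\Lambda,\R)$.

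The Euler form is non-degenerate on the numerical Grothendieck group. After scaling, we therefore have $\lambda_j=\chi(T_j,\,\cdot\,)$ with $T_j\in D^b(X)$. Applying $\mathbf{R}\Hom(T_j,\,\cdot\,)$ to the universal object, we get a perfect complex $W_j$ on $\X$ with
\[
W_{j,x}=\bigoplus_i\mathbf{R}\Hom(T_j,E_i)\otimes H_i .
\]
It is positive because $\lambda_j(E_i)>0$. By Theorem~\ref{bundle}, after scaling again, there is a vector bundle $V_j$ with $[V_j]=[W_j]$. Its rank is $n_j=\lambda_j(\alpha)$. Put $V=\bigoplus V_j$ and $n=\sum n_j$. Then
\begin{equation}\label{Vx}
V_x\cong\bigoplus_iH_i^{\oplus c_i}\qquad\text{with all }c_i>0 .
\end{equation}

\subsection{Reconstruction of the stack}

Consider the coherent sheaf of algebras $\A=\pi_*\sEnd(V)$ on $M$, with its trace $\Tr\colon\A\to\mo_M$. Let $U=\Spec C\subset M$ be an affine open subset. Let $\Spec D'$ be the scheme of algebra homomorphisms $\varphi\colon\A(U)\to\Mat_n$ which satisfy
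\begin{equation}\label{tp}
\varphi(\Tr a)=\tr(\varphi(a))\cdot1\qquad\text{for all }a\in\A(U).
\end{equation}
The action of $\A(U)$ on $V$ defines a morphism from $\pi^{-1}(U)$ to $\mathcal R=[\Spec D'/\GL_n]$.

\begin{prop}\label{recon}
The morphism $\pi^{-1}(U)\to\mathcal R$ is an isomorphism.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{Invariants and closed orbits.}
By (\ref{Vx}), $G_x$ acts faithfully on $V_x$. In the situation of (G2), the frame bundle of $V$ is locally the affine scheme $(\Spec D\times\GL_n)/G_x$. Hence the frame bundle is affine over $M$. Changing notation, we write $\pi^{-1}(U)=[\Spec D/\GL_n]$. Then
\[
D^{\GL_n}=C,\qquad(\Mat_n\otimes D)^{\GL_n}=\A(U),
\]
and we must prove that $D'\to D$ is bijective.

Equivariant polynomial maps $\Mat_n^g\to\Mat_n$ are generated by the coordinate matrices and the traces of their products \cite{Pc1}. By reductivity and (\ref{tp}), the map $\A(U)\to(\Mat_n\otimes D')^{\GL_n}$ is therefore surjective. Its composite with the map to $(\Mat_n\otimes D)^{\GL_n}$ is the identity. Thus
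\begin{equation}\label{cov}
(\Mat_n\otimes D')^{\GL_n}=\A(U)=(\Mat_n\otimes D)^{\GL_n},\qquad D'^{\GL_n}=C .
\end{equation}

Fix $x\in U$, and let $E=\bigoplus E_i\otimes H_i$ be the closed point over it. By (G1), the image of $\A(U)$ in $\End(V_x)$ is $\End_{G_x}(V_x)=\prod\Mat_{c_i}$. So $V_x$ is a semisimple $\A(U)$-module, its orbit in $\Spec D'$ is closed, and its automorphism group is $\prod\GL(H_i)=G_x$. If $I\subset D$ and $I'\subset D'$ are the ideals of the closed orbits over $x$, we conclude that $D'/I'\cong D/I$. We identify equivariant sheaves on this orbit with representations of $G_x$.

Let us say that a representation $F$ of $G_x$ is \emph{of adjoint type} if all its constituents occur in $\bigoplus_{i,j}\Hom(H_i,H_j)$. The spaces $\Ext^p(E,E)$ and their duals are of adjoint type. By (\ref{Vx}),
\begin{equation}\label{detect}
F\text{ of adjoint type and }(\End(V_x)\otimes F)^{G_x}=0\quad\Longrightarrow\quad F=0 .
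\end{equation}

\smallskip
\noindent\textbf{Step 2.} \emph{Surjectivity.}
We have $I/I^2=\Ext^1(E,E)^*$, so the cokernel $F$ of $I'/I'^2\to I/I^2$ is of adjoint type. By (\ref{cov}), both $(\Mat_n\otimes I')^{\GL_n}$ and $(\Mat_n\otimes I)^{\GL_n}$ equal the kernel of $\A(U)\to\End(V_x)$. The second surjects onto $(\End(V_x)\otimes F)^{G_x}$, and the first maps to zero there. So $F=0$ by (\ref{detect}), and $D'\to D/I^p$ is surjective for all $p$.

Put $\overline D=D/\mathfrak m_xD$. By Krull's intersection theorem, the support of $\bigcap_pI^p\overline D$ misses the unique closed orbit of $\Spec\overline D$. This support is closed and invariant, so it is empty. Each isotypic component of $\overline D$ is finite dimensional, and hence embeds in $\overline D/I^p\overline D$ for large $p$. It follows that $D'\to\overline D$ is surjective. This holds for every $x$, and the isotypic components of $D$ are finite $C$-modules. By Nakayama's lemma $D'\to D$ is surjective.

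\smallskip
\noindent\textbf{Step 3.} \emph{Injectivity.}
Let $J$ be the kernel, and put $J_x=J/I'J$. The cotangent complexes of the closed embedding $\pi^{-1}(U)\subset\mathcal R$ give an exact sequence of representations
\[
H^{-1}(\mathbb L_{\X,x})\longrightarrow J_x\longrightarrow H^0(\mathbb L_{\mathcal R,x}).
\]
The stack $\X$ is the truncation of a derived stack whose tangent complex at $E$ is $\mathbf{R}\Hom(E,E)[1]$ \cite{TV}. So the left term is a quotient of $\Ext^2(E,E)^*$. The right term is a subquotient of a sum of copies of $\End(V_x)$, because $\Spec D'$ is closed in some $\Mat_n^g$. Hence $J_x$ is of adjoint type. By (\ref{cov}) we have $(\Mat_n\otimes J)^{\GL_n}=0$, so $J_x=0$ by (\ref{detect}). The support of $J$ thus contains no closed orbit, and $J=0$.
\end{proof}

\section{Proof of Main Theorem~\ref{main}}\label{proof}

\subsection{The algebra $B$ and the isomorphism $\Phi$}\label{algebra}

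For a very ample line bundle $L$ on $M$ we put
\[
A_0=\bigoplus_j\C e_j,\qquad A_t=H^0(M,\A\otimes L^t)\quad(t\ge1),\qquad S=H^0(M,L),
\]
where $e_j$ is the projection of $V$ onto $V_j$. Then $S\subset A_1$ is central, and the trace of $\A$ gives $\Tr\colon A_1\to S$. Replacing $L$ by a power, we may assume that
\begin{equation}\label{gen}
A_{t+1}=S\cdot A_t\qquad\text{for }t\ge1 .
\end{equation}
The algebra $\C\oplus A_{\ge1}$ is then generated in degree one. It is finitely presented, being finite over a central finitely generated subalgebra. Sufficiently high Veronese subalgebras of such an algebra are quadratic \cite{BF}. So, passing to a further power of $L$, we may also assume that $\C\oplus A_{\ge1}$ is defined by quadratic relations.

Fix $k\ge2$, let $B$ and $d$ be as in \S\ref{intrace}, and define
\[
\theta(N)=-k\dim N_0+\dim N_1+\dots+\dim N_k .
\]
The bundle $\bigoplus_{t=0}^kV\otimes\pi^*L^t$ is a family of $B$-modules on $\X$. The elements of $S$ act on it by scalars, so it satisfies (T1) and (T2). This defines
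\[
\Phi\colon\X\to[R/\GL(d)].
\]
We say that $z\in S$ \emph{acts invertibly} on $N$ if $\rho_t(z)$ is bijective for all $0\le t<k$.

\begin{lem}\label{invert}
Let $N$ be a $B$-module of dimension vector $d$. Suppose that $N$ satisfies {\rm(T1)}, or that $k>n^2$. Then $N$ is $\theta$-semistable if and only if some $z\in S$ acts invertibly.
\end{lem}

\begin{proof}
If $z$ acts invertibly, then $\dim N'_t\ge\dim N'_0$ for every submodule $N'$, so $N$ is semistable. Conversely, let $N$ be semistable. The submodule generated by $N_0$ has $\theta\ge0$, so it equals $N$. By (\ref{gen}) we get $N_{t+1}=S\cdot N_t$ for $1\le t<k$. Let $z\in S$ be general.

Suppose that (T1) holds. Then $\rho_t(z)$ is surjective, hence bijective, for $t\ge1$. If $u\in\ker\rho_0(z)$ and $a\in A_1$, then $zau=azu=0$, so $au=0$. Thus $\ker\rho_0(z)$ is a submodule concentrated in degree $0$, and it vanishes by semistability.

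Suppose that $k>n^2$. We use the following case of Green's hyperplane restriction theorem \cite{Gr}: if $C$ is a commutative graded algebra generated in degree one and $\dim C_t\le t$, then $C_t=zC_{t-1}$ for a general linear form $z$. Apply it to the cyclic $\operatorname{Sym}(S)$-modules generated by the elements of a basis of $N_1$. We find that $\rho_t(z)$ is surjective, hence bijective, for $n\le t<k$. Put
\[
N'_t=\ker(z^{n-t}\colon N_t\to N_n)\quad(t<n),\qquad N'_t=0\quad(t\ge n).
\]
This is a submodule, because $z$ is central and $\rho_n(z)$ is injective. Now $0\le\theta(N')\le-k\dim N'_0+n^2$ forces $N'_0=0$. So $z^n\colon N_0\to N_n$ is bijective, and hence so are the remaining maps $\rho_t(z)$.
\end{proof}

For $z\in S$, let $M_z\subset M$ be the affine open set where $z\ne0$. Consider a family of $B$-modules on which $z$ acts invertibly, and use $z$ to identify all $N_t$ with $N_0$. Since $z$ is central, each $a\in A_1$ acts in every degree by the same endomorphism
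\[
\varphi(a/z)=\rho_0(z)^{-1}\rho_0(a).
\]
These endomorphisms satisfy the quadratic relations because $k\ge2$. So $\varphi$ is a representation of
\[
(\C\oplus A_{\ge1})/(z-1)=\A(M_z).
\]
Conversely, every representation of $\A(M_z)$ in which the $e_j$ have ranks $n_j$ arises in this way. This is an equivalence over any base scheme.

By (\ref{gen}), the elements $a/z$ with $a\in A_1$ generate $\A(M_z)$ as an $\mo(M_z)$-module. Condition (T2) gives (\ref{tp}) for these elements. Taking $a\in S$, so that $\Tr a=na$, we see that $\mo(M_z)$ acts by scalars. Hence (\ref{tp}) holds on all of $\A(M_z)$. Conversely, (\ref{tp}) implies that $\mo(M_z)$ acts by scalars, that $e_j$ has rank $n_j$, and that (T1) and (T2) hold.

Let $R_z\subset R$ be the open subscheme where $z$ acts invertibly. We have shown that $[R_z/\GL(d)]$ is the stack $\mathcal R$ of Proposition~\ref{recon} for $U=M_z$. Its preimage under $\Phi$ is $\pi^{-1}(M_z)$, so $\Phi$ is an isomorphism over it. The $M_z$ cover $M$, and the $R_z$ cover $R^{\theta\text{-ss}}$ by Lemma~\ref{invert}. Therefore
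\[
\Phi\colon\M_\sigma(\alpha)\cong\M_B^{\tr}(d,\theta).
\]
The uniqueness of good moduli spaces gives $M_\sigma(\alpha)\cong M_B^{\tr}(d,\theta)$. The choice $r=1$, $k=2$ gives (i).

\subsection{Subobjects and submodules}

For $\beta\in\Lambda$, let $d(\beta)$ be the vector with entry $\lambda_j(\beta)$ at the vertex $(t,j)$.

\begin{lem}\label{sub}
Let $E$ be an object of $\M_\sigma(\alpha)$. The dimension vectors of the submodules $N'\subset\Phi(E)$ with $\theta(N')=0$ are exactly the vectors $d(F)$, where $F$ runs over the subobjects of $E$ in $\p(\phi)$.
\end{lem}

\begin{proof}
The morphism $\Phi\colon\X\to\M_B(d,\theta)$ is a closed embedding, and $\Theta$ is reduced with dense point $1$. So morphisms $\Theta\to\X$ with $1\mapsto E$ are the same as morphisms $\Theta\to\M_B(d,\theta)$ with $1\mapsto\Phi(E)$. Thus filtrations of $E$ in $\p(\phi)$ correspond to filtrations of $\Phi(E)$ by submodules with $\theta=0$.

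Restrict the equality $[V_j]=[W_j]$ to the origin $B\Gm\subset\Theta$, where $\pi^*L$ has weight zero. Comparing weight spaces, we see that $\operatorname{gr}_i\Phi(E)$ has dimension vector $d(\operatorname{gr}_iE)$. Since the $\lambda_j$ are positive on $\Gamma$, the two filtrations jump at the same indices. Filtrations with two steps give the lemma.
\end{proof}

In particular $E$ is stable if and only if $\Phi(E)$ is stable.

\subsection{The case without strictly semistable objects}

We prove (ii). Take $r=1$ and $k=n^2+1$. If all objects are stable, then $\pi$ is a $\Gm$-gerbe, and $\A$ is an Azumaya algebra of degree $n$. By Lemma~\ref{invert}, $\M_B(d,\theta)$ is covered by the open substacks where some $z$ acts invertibly. By \S\ref{algebra}, it remains to prove (\ref{tp}) for every homomorphism $\varphi\colon\A(M_z)\to\Mat_n(C')$, where $C'$ is a commutative $\C$-algebra.

Fix a multilinear central polynomial for $n\times n$ matrices. Its values on $\A(M_z)$ are central and span an ideal of $\mo(M_z)$. This is the unit ideal, because all fibers of $\A$ are isomorphic to $\Mat_n$. Its values on $\Mat_n(C')$ are scalars, so $\varphi$ maps $\mo(M_z)$ into $C'$. The induced map $\A(M_z)\otimes_{\mo(M_z)}C'\to\Mat_n(C')$ is a homomorphism between Azumaya algebras of the same degree. It is therefore an isomorphism, and it preserves reduced traces. This proves (ii).

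\section{Wall-crossing and tilting objects}\label{wall}

\subsection{Variation of the weight}

We prove (iii). Choose $\lambda_1,\dots,\lambda_r$ in \S\ref{taut} to be a basis of $\Hom(\Lambda,\R)$, and take $k=2$. For $\tau$ near $\sigma$, define real numbers $c_j(\tau)$ and a weight $\theta_\tau$ by
\[
\Ima\frac{Z}{Z(\alpha)}-\Ima\frac{Z_\tau}{Z_\tau(\alpha)}=\sum_jc_j(\tau)\lambda_j,\qquad
\theta_\tau(N)=\theta(N)+\sum_jc_j(\tau)\dim e_jN_0 .
\]
Then $\theta_\tau$ is continuous in $\tau$, $\theta_\sigma=\theta$, and $\theta_\tau(d)=0$.

Only finitely many dimension vectors of submodules occur. So for $\tau$ close to $\sigma$, a module $N$ of dimension vector $d$ is $\theta_\tau$-semistable (resp.\ $\theta_\tau$-stable) if and only if it is $\theta$-semistable and $\theta_\tau(N')\ge0$ (resp.\ $>0$) for all $0\ne N'\subsetneq N$ with $\theta(N')=0$. For $F\in\p(\phi)$ we have
\[
\theta_\tau(d(F))=-\Ima\big(Z_\tau(F)/Z_\tau(\alpha)\big).
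\]
By Lemma~\ref{sub}, the condition on $N=\Phi(E)$ is exactly the condition on $E$ in Lemma~\ref{near}. Hence $\M_\tau(\alpha)$ is the open substack $\Phi^{-1}(\M_B^{\tr}(d,\theta_\tau))$ of $\M_\sigma(\alpha)$, and the stable loci correspond. This finishes the proof of Main Theorem~\ref{main}. \qed

\subsection{Proof of Proposition~\ref{notilt}}\label{P3}

Let $H$ be the hyperplane class of $\PP^3$, and put $\omega=2\sqrt3\,H$. We take the doubly tilted heart of \cite{BMT} for $\omega$ and trivial $B$-field, with the central charge
\[
Z=\Big(-\ch_3+\frac{\omega^2}{2}\ch_1\Big)+\sqrt{-1}\Big(\omega\ch_2-\frac{\omega^3}{6}\ch_0\Big).
\]
This is a stability condition by \cite{Ma} and \cite[\S8]{BMS}. The objects $\mo(2)$ and $\mo(-2)[1]$ are tilt-stable \cite[Proposition~7.4.1]{BMT}, and $\Ima Z$ vanishes on them. So their shifts by one lie in the heart, as does the structure sheaf $\mo_p$ of a point. Therefore
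\[
E=\mo_p\oplus\mo(2)[1]\oplus\mo(-2)[2]
\]
is an object of the heart with $\Ima Z(E)=0$, and it is semistable of phase $1$.

Suppose that $T$ is a tilting object and that $\mathbf{R}\Hom(T,E)$ lies in a single degree. After shifting $T$, we may assume that this degree is $0$. Then $\chi(T,\,\cdot\,)$ is non-negative on each summand of $E$. Write $\ch(T)=(a,bH,cH^2,\ast)$. By Riemann--Roch,
\[
a=\chi(T,\mo_p)\ge0,\qquad 10a-8b+4c=\chi(T,\mo(2))-\chi(T,\mo(-2))\le0 .
\]
It follows that
\[
\chi(T,T)=a^2-2b^2+4ac\le-a^2-2(b-2a)^2\le0 .
\]
But a tilting object has $\chi(T,T)=\dim\End(T)>0$. This is a contradiction. \qed

\end{document}
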